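\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\eps}{{\varepsilon}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\XX}{\mathcal X}
\newcommand{\JJ}{\mathcal J}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Generic singularities for perturbations of the catenoid]{On generic singularity formation for perturbations of the catenoid under vanishing mean curvature flow on Minkowski space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an open and dense set of axially symmetric perturbations of the catenoid, of arbitrary size and in the usual Sobolev topology, develops a singularity in finite time under the hyperbolic vanishing mean curvature flow. This remains true if the norms carry a weight $r^\delta$ with $\delta<\frac12$, and it is false for $\delta\geq\frac12$.
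\end{abstract}

\maketitle

\section{Introduction}

A surface in $\R^3$ moves by hyperbolic vanishing mean curvature flow if it sweeps out a timelike hypersurface of zero mean curvature in Minkowski space $\R^{1+3}$. Where the surface is a graph $z=\phi(t,x)$, this means
\begin{equation}\label{eq:graph}
\partial_t\Big[\frac{\phi_t}{\sqrt{1+|\nabla\phi|^2-\phi_t^2}}\Big]=\nabla\cdot\Big[\frac{\nabla\phi}{\sqrt{1+|\nabla\phi|^2-\phi_t^2}}\Big].
\end{equation}
The static solutions are the minimal surfaces. The plane is stable \cite{Bren}, \cite{Lin}. The next example is the \emph{catenoid}, obtained by rotating the curve
\begin{equation}\label{eq:cat}
(r,z)=\gamma_0(y)=(\jy,\operatorname{arsinh}y),\qquad \jy=\sqrt{1+y^2},
\end{equation}
about the $z$-axis. It is unstable as a critical point of the area \cite{FS}. Krieger and Lindblad \cite{KL} began the study of its dynamics. They proved local existence, and showed that radial perturbations supported far from the collar stay regular until they approach it. Guided by the parabolic flow, they raised the question of singularity formation for \emph{generic} perturbations.

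Later work has concentrated on the exceptional perturbations that do not grow. Donninger, Krieger, Szeftel and Wong \cite{DKSW} constructed a codimension one manifold of symmetric data whose solutions converge to the catenoid. Higher dimensional catenoids were treated without symmetry in \cite{LOS}, \cite{OS}, \cite{Tang}. Off this manifold one expects the collar either to collapse (see \cite{DKSW} and the discussion in \cite{Wong}) or to open up and expand forever, as in the picture of brane annihilation of Callan and Maldacena \cite{CM}. Singularities are known to form for closed planar strings \cite{NT}, for compact axially symmetric membranes \cite{Wong}, and for special noncompact data \cite{BMP}, \cite{CL}, including catenoids into which a long cylinder has been glued \cite{DKSW}.

In this paper we answer the question of generic singularity formation in axial symmetry, with no restriction on the size of the perturbation. We measure perturbations in the Sobolev norms of the catenoid, with an optional weight $r^\delta$. First, \emph{if $0\leq\delta<\frac12$, then an open and dense set of data becomes singular in finite time} (Theorem \ref{thm:main}). In particular the catenoid, and every other global solution in this class, is destroyed by arbitrarily small smooth perturbations of compact support. Second, \emph{if $\delta\geq\frac12$, then there is an open set of data with global solutions} (Theorem \ref{thm:sharp}). The threshold corresponds to the pointwise decay rate $r^{-1}$, which is that of the slope of the catenoid itself.

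The first statement may be unexpected, since opening the collar looks like a way to escape singularities. The mechanism is a blue shift. An expanding collar accelerates towards the waves coming in from infinity, and we show that along a sequence of times its Lorentz factor is at least of order $t/\log t$. An incoming wave of amplitude $t^{-1}\log^2t$ then suffices to make the two characteristic directions meet. As in Christodoulou's work on naked singularities \cite{Chr}, we extract the instability from the sole assumption that the solution is exceptional, which here means global. The reduction to characteristic angles is modelled on the theory of strings \cite{BC}, \cite{NT}, and our first virial argument is in the spirit of \cite{PS}. We do not determine the local form of the generic singularity, and we do not treat data without symmetry.

\section{Local existence and energy estimates}

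\subsection{The initial value problem}
We write points of the generating curve as $X=r+iz$. Fix an integer $N\geq3$ and $\delta\geq0$, and put
\[
\|f\|_{N,\delta}^2=\sum_{k\leq N}\int_\R\jy^{1+2\delta}|\partial_y^kf|^2\,dy .
\]
For $\delta=0$ this is equivalent to the $H^N$ norm on the catenoid. For $k<N$ the function $\jy^{1/2+\delta}|\partial_y^kf|$ is bounded by $C\|f\|_{N,\delta}$ and vanishes at infinity. Let $\XX^{N,\delta}$ be the set of pairs $d=(\gamma,\nu)$, where $\gamma:\R\to\{r>0\}$ is an immersion, $|\nu|<1$, and
\[
\|\gamma-\gamma_0\|_{N,\delta}+\|\nu\|_{N-1,\delta}<\infty .
\]
Here $\nu$ is the velocity in the direction of the normal $-i\gamma'/|\gamma'|$. The set $\XX^{N,\delta}$ is open in an affine Hilbert space.

A timelike surface of revolution with vanishing mean curvature can be parametrized as $X(t,\sigma)$ so that
\begin{equation}\label{eq:X}
X_t\cdot X_\sigma=0,\qquad |X_t|^2+r^2|X_\sigma|^2=1,\qquad X_{tt}=(r^2X_\sigma)_\sigma-r|X_\sigma|^2 ;
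\end{equation}
see \cite{Hop} and \cite[Section 4]{Wong}. Initially $d\sigma=r|\gamma'|(1-\nu^2)^{-1/2}dy$. Let $D_\pm=\partial_t\pm r\partial_\sigma$. We call the integral curves of $D_+$ and $D_-$ \emph{right-moving} and \emph{left-moving rays}. The constraints allow us to write
\[
D_+X=e^{i\alpha},\qquad D_-X=e^{i\beta},\qquad \chi=\tfrac12(\alpha-\beta)\in(0,\pi),\qquad \psi=\tfrac12(\alpha+\beta),
\]
so that $X_t=\cos\chi\,e^{i\psi}$ and $rX_\sigma=i\sin\chi\,e^{i\psi}$. The equation becomes
\begin{equation}\label{eq:angles}
D_-\alpha=F,\qquad D_+\beta=-F,\qquad F=\frac{\sin\alpha-\sin\beta}{2r}=z_\sigma .
\end{equation}
We normalize the angles by $\alpha\to0$, $\beta\to-\pi$ as $\sigma\to+\infty$. The reflection $(\sigma,z,\alpha,\beta)\mapsto(-\sigma,-z,-\beta,-\alpha)$ preserves the equations and exchanges the two ends. For the catenoid, $\alpha=\theta(y)$ and $\beta=\theta(y)-\pi$, where $e^{i\theta}=(y+i)/\jy$.

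\subsection{Null coordinates}
Since $|D_\pm r|\leq1$, every ray can be followed back to a \emph{foot} on the initial curve. For a given point, let $v$ be the parameter $y$ of the foot of its left-moving ray, and let $-u$ be that of its right-moving ray. Then $\partial_v=AD_+$ and $\partial_u=BD_-$ with $A,B>0$. With $K=r_t/r=(\cos\alpha+\cos\beta)/(2r)$ we have $[D_-,D_+]=K(D_+-D_-)$, and therefore
\begin{equation}\label{eq:null}
\begin{gathered}
\alpha_u=BF,\qquad \beta_v=-AF,\qquad A_u=B_v=-ABK,\\
(t,\sigma,X)_v=A(1,r,e^{i\alpha}),\qquad (t,\sigma,X)_u=B(1,-r,e^{i\beta}).
\end{gathered}
\end{equation}
On the initial line $u+v=0$ we have $A=B=|\gamma'|/(2\sin\chi)$. The last equation in \eqref{eq:null} is propagated by the others. The system is semilinear and is covariant under relabelling of the rays. It remains regular as long as $r>0$, \emph{whether or not $\chi\in(0,\pi)$}.

\begin{prop}\label{prop:local}
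Each $d\in\XX^{N,\delta}$ has a unique maximal solution on $[0,T(d))\times\R$ for which $r$ and $\sin\chi$ are bounded away from zero on compact time intervals. The function $T$ is lower semicontinuous. If $T(d)<\infty$, then $\inf r=0$ or $\inf\sin\chi=0$.
\end{prop}

This is the standard local theory; see \cite[Section 2]{KL} and \cite[Sections 4--6]{Wong}. Indeed, $(r,\alpha,\beta)$ solves a symmetric hyperbolic system, which is well posed in $H^{N-1}_{loc}$ in both time directions \cite{Kato}. By \eqref{eq:null}, the quantities $\alpha,\beta,\log A,\log B$ change by at most $\int dt/r$ along their rays. This gives the continuation criterion, and it shows that nothing happens far out on the ends in bounded time.

We call $d$ \emph{singular} if $T(d)<\infty$, and \emph{global} otherwise. Thus a singular solution reaches the axis or the speed of light in finite time.

\begin{lemma}\label{lem:cauchy}
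(a) Suppose that \eqref{eq:null} with datum $d$ has a solution with $r>0$ on a triangle $\Delta=\{u\leq u_1,\ v\leq v_1,\ u+v\geq0\}$. Then so does every $d'$ near $d$, with continuous dependence in $C^0(\Delta)$. If $d'$ is global, this solution is part of its global solution, and so $0<\chi<\pi$ on $\Delta$.

(b) Let $T<T(d)$ and let $f\in H^{N-1}$ have compact support. Keep the curve at time $T$ and replace $\chi$ by $\chi-\eps f$. For small $\eps$ the new solution exists on $[0,T]$, and it has an initial datum $d_\eps$ with $d_\eps\to d$ in $\XX^{N,\delta}$ as $\eps\to0$.
\end{lemma}
\begin{proof}
(a) The first claim follows from Gr\"onwall's inequality. Let $\Omega$ be the range of $(u,v)$ for a global solution. It is relatively open in the half plane, and with each point it contains the triangle below that point. So the two solutions agree on $\Omega\cap\Delta$. Hence $(t,\sigma)$ is bounded on this set, which is therefore closed and equal to $\Delta$.

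(b) The new parameter $\tilde\sigma(\sigma)$ tends to $\sigma$ in $H^N_{loc}$, and it is a translation on each side of the support of $f$. So the Cauchy data at time $T$ converge in $H^N_{loc}\times H^{N-1}_{loc}$, and then so do those at time $0$. By finite speed of propagation the latter, as functions of $\sigma$, are unchanged outside a fixed compact set.
\end{proof}

We shall compare a solution with a second one, marked by tildes, at equal values of $(u,v)$. The differences
\[
a=\tilde\alpha-\alpha,\quad b=\tilde\beta-\beta,\quad \hat a=\log(\tilde A/A),\quad \hat b=\log(\tilde B/B),\quad \xi=\tilde X-X
\]
are viewed as functions of the coordinates $(t,\sigma)$ of the first solution. They satisfy
\begin{equation}\label{eq:diff}
\begin{aligned}
D_-a&=e^{\hat b}\tilde F-F,& D_-\hat a&=K-e^{\hat b}\tilde K,& D_-\xi&=e^{\hat b+i\tilde\beta}-e^{i\beta},\\
D_+b&=F-e^{\hat a}\tilde F,& D_+\hat b&=K-e^{\hat a}\tilde K,& D_+\xi&=e^{\hat a+i\tilde\alpha}-e^{i\alpha}.
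\end{aligned}
\end{equation}

\subsection{Energy estimates}
The energy is $2\pi\int d\sigma$, which has to be renormalized. Let $G(r)=\int_1^r\sqrt{s^2-1}\,ds$ for $r\geq1$ and $G=0$ otherwise, and put $U^\pm=\sigma-z\mp G(r)$. Where $r\geq1$ we set
\[
\vartheta=\arcsin\frac1r,\qquad p=r\sin\frac{\alpha-\vartheta}2,\qquad q=r\sin\frac{\beta+\pi-\vartheta}2 .
\]
Both $p$ and $q$ vanish on the right half of the catenoid, and
\begin{equation}\label{eq:flux}
D_+U^+=\frac{2p^2}r,\qquad D_-U^+=-\frac{2q^2}r,\qquad U^+_\sigma=\frac{p^2+q^2}{r^2}.
\end{equation}
At $t=0$ we have $p=o(r^{1/2})$ as $\sigma\to+\infty$, and $U^+$ has a finite limit $U^+_\infty$. This limit is the same at all times, because for large $\sigma$ the value $U^+(t,\sigma)$ lies between the values at the two feet. By reflection, $U^-$ has a constant limit $U^-_\infty$ as $\sigma\to-\infty$. Let $\mathcal E=U^+_\infty-U^-_\infty$.

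Let $m(t)=\min_\sigma r(t,\sigma)$ be the radius of the collar, attained at a point $\sigma_0(t)$. For $\pm(\sigma-\sigma_0)>0$ define
\[
\omega=\pm rr_\sigma,\qquad e=U^\pm_\sigma\ \text{ if }r\geq1,\qquad e=1\ \text{ if }r<1 .
\]
Then $e\geq0$, and
\begin{equation}\label{eq:omega}
|r_t|\leq1-|\omega|,\qquad \int f(r)\,\omega\,d\sigma=2\int_m^\infty f(r)\,r\,dr
\end{equation}
for bounded $f$ of bounded support. On the right, $1-\omega=\sin^2\frac\alpha2+\cos^2\frac\beta2$. Comparing with \eqref{eq:flux} and reflecting, we obtain
\begin{equation}\label{eq:compare}
\sqrt{1-\omega}\leq\sqrt e+2/r\qquad\text{for }r\geq1 .
\end{equation}

\begin{lemma}\label{lem:energy}
Let $P(t)=\int e\,d\sigma$ and $H(t)=\int_{r\leq4}|z_\sigma|\,d\sigma$. Then, with an absolute constant $C$,
\[
P\leq\mathcal E+m^2+H,\qquad \big|\{\sigma:r\leq\lambda\}\big|\leq C(P+H+\lambda^2)\quad\text{for }\lambda\geq1 .
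\]
\end{lemma}
\begin{proof}
Integrating $U^\pm_\sigma$ on the two sides of $\sigma_0$ gives $P=\mathcal E+2G(m)+\int_{r<1}z_\sigma\,d\sigma$. For $r\leq4$ we have $1\leq e+|z_\sigma|+G'(r)\omega/r$. For $r\geq4$, \eqref{eq:compare} gives $1\leq4e+2\omega$. Now use \eqref{eq:omega}.
\end{proof}

\subsection{Estimates on the ends}
For a point $x=(t,\sigma)$ let
\[
\rho(x)=\inf_{\sigma'\geq\sigma}r(t,\sigma'),\qquad E(x)=U^+_\infty-U^+(x).
\]
The function $\rho$ is continuous, and it is $1$-Lipschitz in $t$ along rays. Let $x_+(s)$ be the point reached from $x$ after time $s$ on the right-moving ray. Let $x_-(s)$ be the point reached by following the left-moving ray \emph{backward} for time $s$. With $r=r(x)$ we define
\[
M_\pm f(x)=\frac{\sqrt r}2\int f(x_\pm(s))\,(r+s)^{-3/2}\,ds ,
\]
where the integral is over all $s\geq0$ for which $x_\pm(s)$ is defined. Note that $M_\pm1\leq1$.

\begin{lemma}\label{lem:end}
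There is an absolute constant $C_*$, and for each $C_0\geq1$ there is $\rho_0$, such that the following holds whenever $\rho(x)\geq\rho_0$ and $E(x)\leq C_0$. Along $x_\pm(s)$ we have $0\leq E\leq E(x)$ and $\rho\geq r-1$, and
\begin{equation}\label{eq:rays}
0\leq r(x)+s-r(x_\pm(s))\leq1,\qquad \int_{x_+}\frac{2p^2}r\,ds\leq E(x),\qquad\int_{x_-}\frac{2q^2}r\,ds\leq E(x).
\end{equation}
If $r_0,p_0$ are the values at the foot of $x_-$, then at $x$
\begin{equation}\label{eq:p}
|p|\leq(1+C_*/r)\big(\sqrt{r/r_0}\,|p_0|+M_-|q|\big).
\end{equation}
If the solution is global, then $\sqrt{B/r}\,q$ has a limit $Q(u)$ along $x_+$, and at $x$
\begin{equation}\label{eq:q}
|q|\leq\sqrt{r/B}\,|Q|+(1+C_*/r)M_+|p| .
\end{equation}
\end{lemma}
\begin{proof}
As long as $\rho\geq2$ on the ray, \eqref{eq:flux} gives $0\leq E\leq E(x)$ and the two integral bounds. Where $r\geq2$ and $r_\sigma<0$ we have $U^+_\sigma\geq\frac12$ and $(r^2)_\sigma\geq-2$. Hence $r^2-\rho^2\leq4E$. The quantity $1-\frac d{ds}r(x_\pm(s))$ equals $1-\cos\alpha\lesssim(p^2+1)/r^2$ on $x_+$, and $1+\cos\beta\lesssim(q^2+1)/r^2$ on $x_-$. For large $\rho_0$, a continuity argument first gives $r(x_\pm(s))\geq r(x)+\frac s2-1$, and then shows that the integral of this quantity is $O(C_0/\rho_0)$. This proves everything up to \eqref{eq:rays}.

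Put $\alpha'=\frac12(\alpha-\vartheta)$ and $\beta'=\frac12(\beta+\pi-\vartheta)$. From \eqref{eq:null} and $D_\pm\vartheta=-r^{-1}\tan\vartheta\,D_\pm r$ we find
\[
D_-\big(\sqrt{rA}\sin\alpha'\big)=\frac{\sqrt{rA}}{2r}\big[\cos(\alpha'-\beta')\sin(\beta'+\vartheta)-\tan\vartheta\cos\alpha'\cos(2\beta'+\vartheta)\big].
\]
The bracket equals $\kappa\sin\beta'$, where
\[
\kappa=\cos\vartheta\cos(\alpha'-\beta')+\sin\vartheta\sin(\alpha'+\beta')+2\sin\vartheta\tan\vartheta\cos\alpha'\cos\beta' .
\]
The computation for $D_+$ is the same, with the opposite sign. Thus
\[
D_-\big(\sqrt{A/r}\,p\big)=\frac{\kappa\sqrt A}{2r^{3/2}}\,q,\qquad D_+\big(\sqrt{B/r}\,q\big)=-\frac{\kappa\sqrt B}{2r^{3/2}}\,p,\qquad|\kappa|\leq1+\frac Cr .
\]
Since $\cos\alpha-1\leq2rK\leq1+\cos\beta$, the ratios $A(x_-(s))/A(x)$ and $B(x_+(s))/B(x)$ are at most $1+C/r(x)$. Integration gives \eqref{eq:p} and \eqref{eq:q}. The integrals converge, because by \eqref{eq:rays} and the Cauchy--Schwarz inequality
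\begin{equation}\label{eq:tail}
\text{the part $s\geq S$ of $M_+|p|$ or $M_-|q|$ is at most }\sqrt{E(x)\,r/(r+S)} .\qedhere
\end{equation}
\end{proof}

\section{Generic singularity formation}

\begin{theorem}\label{thm:main}
Let $N\geq3$ and $0\leq\delta<\frac12$. Then the set of data whose solution becomes singular in finite time contains an open and dense subset of $\XX^{N,\delta}$.
\end{theorem}

Since $\nu\mapsto-\nu$ reverses time, the same holds for the data that become singular in both time directions. Since $C_0^\infty$ is dense, every datum is made singular by arbitrarily small perturbations in $C_0^\infty$.

The theorem follows from four propositions. The first two concern global solutions with an unbounded collar, and the last two those with a bounded collar. Constants may depend on $d$ unless they are called absolute.

\begin{prop}\label{prop:expand}
Let $d$ be global with $m$ unbounded. Then $m(t)\geq t-C$. Moreover, there are points $x_j=(t_j,\sigma_j)$ with $t_j\to\infty$ and
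\[
\sigma_j\geq0,\qquad r(x_j)\leq t_j+C,\qquad\sin\chi(x_j)\leq Ct_j^{-1}\log t_j .
\]
\end{prop}

\begin{prop}\label{prop:blue}
Let $\delta<\frac12$, and let $d$ be global with $m$ unbounded. Then every neighbourhood of $d$ contains a nonempty open set of singular data.
\end{prop}

\begin{prop}\label{prop:bounded}
Let $d$ be global with $m$ bounded. Then there is a smooth function $\sigma_c(t)$ with $\sigma_c'\to0$ and the following property. Put $y=\int_{\sigma_c(t)}^\sigma r^{-1}d\sigma$, and let $\JJ_T$ be the causal future of $\{t=T,\ |y|\leq1\}$. Then
\[
\Theta(T):=\sup_{\JJ_T}\Big(\big|r^{-1}-\jy^{-1}\big|+\big|e^{i\alpha}-e^{i\theta(y)}\big|+\big|e^{i\beta}+e^{i\theta(y)}\big|\Big)\to0\quad\text{as }T\to\infty .
\]
Also $\cos\chi\to0$ as $t\to\infty$, uniformly where $r$ is bounded.
\end{prop}

\begin{prop}\label{prop:leave}
There are absolute constants $\eta_0,R_1>0$ with the following property. Let $d$ be global with $m$ bounded, and let $n>0$. Then every neighbourhood of $d$ contains a nonempty open set in which each global solution has $|\cos\chi|>\eta_0$ at some point with $t>n$ and $r<R_1$.
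\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\mathcal G$ be the set of global data, and let $\mathcal G_\infty$ be the subset on which $m$ is unbounded. For $n\in\mathbb N$ let $\mathcal G_n$ be the subset on which $m$ is bounded and $|\cos\chi|\leq\eta_0$ for $t>n$, $r<R_1$. By Proposition \ref{prop:bounded} these sets cover $\mathcal G$. By Propositions \ref{prop:blue} and \ref{prop:leave} each of them is nowhere dense. So $\mathcal G$ is meagre. But $\mathcal G=\bigcap_n\{T(d)>n\}$ is a countable intersection of open sets. By Baire's theorem it cannot be dense in any nonempty open set.
\end{proof}

\subsection{Acceleration of the collar}
\begin{proof}[Proof of Proposition \ref{prop:expand}]
\textbf{Linear growth.} By \eqref{eq:X},
\[
(r_t/r)_t=(rr_\sigma)_\sigma-r^{-2}(r_t^2+r^2z_\sigma^2),\qquad r_t^2+r^2z_\sigma^2\leq1-\omega^2 .
\]
Since $rr_\sigma\to\pm1$ on the ends, the function $\Pi=\int r^{-1}r_t\,d\sigma$ satisfies
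\[
\Pi'\geq2-\int r^{-2}(1-\omega^2)\,d\sigma .
\]
Consider a time at which $m$ is large. Then $H=0$, and Lemma \ref{lem:energy} gives $P\leq m^2+C$ and $\int r^{-k}d\sigma\lesssim m^{2-k}$ for $k=3,4$. By \eqref{eq:omega} and \eqref{eq:compare},
\[
|\Pi|\leq\int\frac{1-\omega}r\,d\sigma\leq m+C,\qquad\int(1-\omega)\min\Big(1,\frac{2m^2}{r^2}\Big)d\sigma\leq m^2+Cm .
\]
Let $R=r^2/m^2$. Put $h(R)=\frac12(1-\sqrt{R-1})^2$ for $1\leq R\leq2$, and $h(R)=0$ for $R\geq2$. Then
\[
(1-\omega^2)/R\leq(1-\omega)\min(1,2/R)+2\omega h(R).
\]
This is clear if $R\geq2$ or $\omega\leq0$. Otherwise it follows from $(1-\omega)(\omega-(R-1))\leq\omega(1-\sqrt{R-1})^2$. By \eqref{eq:omega}, the last term integrates to $2m^2\int h\,dR=m^2/6$. Hence $\Pi'\geq\frac56-C/m$.

Fix $m_1>m(0)$ so that $\Pi'\geq\frac45$ and $|\Pi|\leq m+C$ whenever $m\geq m_1$. The bounded components of $\{m>m_1\}$ then have uniformly bounded length. Since $m$ is $1$-Lipschitz and unbounded, there is an unbounded component. On it we obtain
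\begin{equation}\label{eq:linear}
m(t)\geq\tfrac45t-C .
\end{equation}

\textbf{A monotonicity formula.} Take $R_0\geq m(0)+2$ large and put $\tau=t+R_0$. Let $\sigma_\pm(t)$ be the two outgoing rays that start where $r=R_0$. We have $r\leq\tau$ between them. By Lemma \ref{lem:end}, $r\geq\tau-1$ on and outside them. Hence $\sigma_\pm=\pm\tau^2/2+O(\tau)$. The lag $L=\tau-m$ is nondecreasing and at least $2$, so $\sigma_-<\sigma_0<\sigma_+$. In the rest of this proof all $\sigma$-integrals are over $[\sigma_-,\sigma_+]$.

Put $J^0=6r-4\tau-2rr_t+zz_t$ and $J^1=2r^3r_\sigma-r^2zz_\sigma$. From \eqref{eq:X},
\begin{align*}
\partial_tJ^0+\partial_\sigma J^1&=6r_t-4-2r_t^2+4\omega^2+z_t^2+r^2z_\sigma^2\\
&=-3\big((1-r_t)^2-\omega^2\big)\leq0 .
\end{align*}
The right boundary contributes $rJ^0-J^1$ to $\frac d{dt}\int J^0d\sigma$. With $\Gamma=r(\tau^2-r^2)$,
\[
rJ^0-J^1+D_+\Gamma=(\tau-r)^2+(1-\cos\alpha)(5r^2-\tau^2)+\tfrac12rD_+(z^2).
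\]
Along this ray \eqref{eq:rays} gives $\int r(1-\cos\alpha)\,dt\lesssim\log\tau$ and $|z|\lesssim\log\tau$. So the time integral of the right side is $O(\tau\log^2\tau)$, where the last term is integrated by parts. The left boundary is treated by reflection. Writing $\Gamma_\pm$ for the boundary values, we conclude that
\begin{equation}\label{eq:mono}
\int J^0d\sigma+\Gamma_++\Gamma_-\leq C\tau\log^2\tau .
\end{equation}

\textbf{The lag is bounded.} Let $W=W_0+W_1$, where $W_0=\int(\tau^2-r^2)\,d\sigma$ and $W_1=\frac12\int z^2d\sigma$. Then
\[
W_0'=2\int(\tau-rr_t)\,d\sigma+\Gamma_++\Gamma_-,\qquad W_1'=\int zz_t\,d\sigma+O(\tau\log^2\tau).
\]
Therefore \eqref{eq:mono} yields
\[
W'\leq6\int(\tau-r)\,d\sigma+C\tau\log^2\tau\leq\frac{6W}{\tau+m}+C\tau\log^2\tau .
\]
By \eqref{eq:linear} we first get $W\lesssim\tau^{7/2}$. On the other hand, for large $t$,
\[
W\geq\int(\tau^2-r^2)\,\omega\,d\sigma\geq2\int_m^{\tau-1}(\tau^2-r^2)\,r\,dr\gtrsim\tau^2L^2 .
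\]
Thus $L\lesssim\tau^{3/4}$ and $6/(\tau+m)\leq3/\tau+C\tau^{-5/4}$, which improves the bound to $W\lesssim\tau^3$. Next, $\tau-rr_t\geq r(1-r_t)\geq r\omega$, so $W_0'\geq4\int_m^{\tau-1}r^2dr\gtrsim\tau^2L$. We integrate over $[t,2t]$ and use that $L$ is nondecreasing. This gives $L\lesssim1$.

\textbf{The Lorentz factor.} Now write
\[
J^0=2r(1-r_t-\omega)+4(r-m)+zz_t+(2r\omega-4L).
\]
Let $r_\pm$ be the boundary values of $r$. As $L$ is bounded,
\[
\int(2r\omega-4L)\,d\sigma=2\tau^2\sum_\pm(r_\pm-m)-4L\tau^2+O(\tau)=-\Gamma_+-\Gamma_-+O(\tau).
\]
So \eqref{eq:mono} becomes
\[
\int\big[2r(1-r_t-\omega)+4(r-m)\big]d\sigma+W_1'\leq C\tau\log^2\tau .
\]
Both terms in the bracket are nonnegative, and so is $W_1$. Integrating in time, we find arbitrarily large $t$ for which
\[
\int(1-r_t-\omega)\,d\sigma\lesssim\log^2t,\qquad\int(r-m)\,d\sigma\lesssim t\log^2t .
\]
For such $t$ let $\Sigma$ be the part of $[\sigma_-,\sigma_+]$ where $r-m\leq C_1t^{-1}\log^2t$. If $C_1$ is large, then $\Sigma\cap\{\sigma\geq0\}$ has measure at least $t^2/4$. As in \eqref{eq:omega} we have $\int_\Sigma\omega\,d\sigma\lesssim\log^2t$, whence $\int_\Sigma(1-r_t)\,d\sigma\lesssim\log^2t$. Since $\sin^2\chi=1-|X_t|^2\leq2(1-r_t)$, some point of $\Sigma\cap\{\sigma\geq0\}$ has the required properties.
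\end{proof}

\subsection{The blue shift}
\begin{proof}[Proof of Proposition \ref{prop:blue}]
Let $x_j$ be as in Proposition \ref{prop:expand}, with null coordinates $(u_j,v_j)$, and let $\Delta_j$ be the triangle below it. At the foot of the left-moving ray through $x_j$ we have $\sigma\geq\int_0^{t_j}m\,dt\geq t_j^2/2-Ct_j$ and $r\leq2t_j+C$. Hence $v_j\sim t_j$. Fix $f\in C_0^\infty(-1,1)$ with $f(0)=1$, and put
\[
d_j=\big(\gamma,\ \nu+\lambda f(\cdot-v_j)\big),\qquad\lambda=\pm t_j^{-1}\log^2t_j .
\]
The distance from $d_j$ to $d$ is $O(t_j^{\delta-1/2}\log^2t_j)$, which tends to zero.

We compare the two solutions of \eqref{eq:null} on $\Delta_j$. They agree outside the strip $S=\Delta_j\cap\{v\geq v_j-1\}$. On a left-moving ray in $S$ with foot at radius $r_0$ we have $r\geq\max(t-C,r_0-t)\gtrsim t_j$. Since $t\leq t_j$, it follows that $A\sim1$ in $S$. Thus a right-moving ray spends only a bounded time in $S$.

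Let $\Xi=(a,\hat a,b,\hat b,\xi/t_j)$, which is $O(|\lambda|)$ initially. While $\Xi$ is small, \eqref{eq:diff} shows that $D_-(a,\hat a)$ and $D_+(b,\hat b,\xi/t_j)$ are $O(|\Xi|/t_j)$. By Gr\"onwall's inequality the perturbed solution exists on all of $\Delta_j$, and $|\Xi|\lesssim|\lambda|$. For $t\geq C$, the right-moving rays in $S$ have entered through $v=v_j-1$, where $\Xi=0$. Hence
\[
(b,\hat b,\xi/t_j)=O(|\lambda|/t_j)\qquad\text{for }t\geq C .
\]
On the ray $v=v_j$ we have $a=-\lambda(1+o(1))$ at $t=0$, and
\[
D_-a=\frac{\sin(\alpha+a)-\sin\alpha}{2r}+O\big(t_j^{-1}|(b,\hat b,\xi/t_j)|\big).
\]
The first term is $a$ times a function of size $O(1/t_j)$. The second has integral $O(|\lambda|/t_j)$. Therefore, at $(u_j,v_j)$,
\[
\tilde\chi-\chi=\tfrac12(a-b)=-c_j\lambda,\qquad c_j\sim1 .
\]
But $\chi(x_j)$ is within $o(|\lambda|)$ of $0$ or $\pi$. For large $j$ and the appropriate sign of $\lambda$ we obtain $\tilde\chi(u_j,v_j)\notin[0,\pi]$. By Lemma \ref{lem:cauchy}(a), no datum near $d_j$ is global.
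\end{proof}

\subsection{Solutions with a bounded collar}
\begin{proof}[Proof of Proposition \ref{prop:bounded}]
\textbf{The energy bound.} We first rule out long thin necks. Take a smooth $\Phi_0\geq0$ on $(0,\infty)$ with $\Phi_0(s)=2-\sqrt s$ for $s\leq1$ and $\Phi_0(s)=0$ for $s\geq2$. Let $\Phi(r)=\sqrt\Lambda\,\Phi_0(r/\Lambda)$ and $Y=\int\Phi(r)\,d\sigma$. Then
\[
Y''=\int\Big[\Phi''(r_t^2-\omega^2)-\frac{\Phi'}r(\omega^2+r^2z_\sigma^2)\Big]d\sigma .
\]
For $r\leq\Lambda$ the integrand equals
\[
\tfrac14r^{-3/2}(r_t^2+\omega^2+2r^2z_\sigma^2)=\tfrac14r^{-3/2}(\cos^2\psi+\sin^2\chi)\geq\tfrac12r^{-1/2}|z_\sigma| .
\]
For $\Lambda\leq r\leq2\Lambda$ it is $O(\Lambda^{-3/2})$. Fix $\Lambda$ large. By Lemma \ref{lem:energy} we get $Y''\geq\frac18H-C$ and $Y\lesssim1+H$, and so $Y''\geq cY-C$ with $c>0$. Since $|r_t|\leq1$, we also have $0\leq Y\lesssim(1+t)^2$. Hence $Y$ is bounded, as otherwise it would grow exponentially. Testing $Y''\geq\frac18H-C$ against bump functions, we find $\int_t^{t+1}H\lesssim1$. So there is $C_0\geq\max(1,P(0))$ such that every unit interval contains a time with $P\leq C_0$.

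This has two consequences, valid at all times. First, $E(x)\leq C_0$ if $\rho(x)\geq\sup m+3$. To see this, follow the right-moving ray back to such a time and use \eqref{eq:flux}. Second,
\begin{equation}\label{eq:hump}
r(t,\sigma_2)\leq\max\big(r(t,\sigma_1),r(t,\sigma_3)\big)+C\qquad\text{for }\sigma_1<\sigma_2<\sigma_3 .
\end{equation}
Indeed, the set $\{\omega<0,\ r\geq2\}$ has measure at most $2P$, while $|(r^2)_\sigma|\leq2$ and $|r_t|\leq1$.

\textbf{Decay on the ends.} Fix $\rho_1$ large. Let $\mathcal D$ be the union of the regions $\{u\leq u(x),\ v\geq v(x)\}$ over all $x$ with $\rho(x)\geq\rho_1$. Its points have the form $(x_+(s))_-(s')$. So Lemma \ref{lem:end} applies throughout $\mathcal D$, and $\mathcal D$ is invariant under $x\mapsto x_\pm(s)$.

On a left-moving ray, $(B/r)q^2du=(q^2/r)\,dt$. By \eqref{eq:rays} and Fatou's lemma, $Q$ is square integrable on the interval $u(\mathcal D)$. Each right-moving ray in $\mathcal D$ has $\rho\to\infty$. So if $t\to\infty$ in $\mathcal D$ with $r$ bounded, then $u$ tends to the upper endpoint of this interval. It follows that
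\begin{equation}\label{eq:norad}
\int(r/B)\,Q^2\,dt\to0
\end{equation}
along segments in $\mathcal D$ on which $r$ is bounded and $t\to\infty$. Here the segments may lie on left-moving rays, where $dt=B\,du$, or on lines $\sigma=$ const, where $dt=2B\,du$.

Let $\varpi=1+6C_*/r$. Let $\mu$ be the supremum of all limits of $|p|/\varpi$ along sequences in $\mathcal D$ with $t\to\infty$ and $r$ bounded. Along such a sequence $p_0/\sqrt{r_0}\to0$, so $\mu$ is finite by \eqref{eq:p} and \eqref{eq:tail}. We claim that $\mu=0$.

Suppose that $\mu>0$. By \eqref{eq:rays}, the set of $s$ with $|p(x_+(s))|\geq\mu/2$ has measure at most $2C_0/\mu^2$ with respect to $ds/(r+s)$. Define $\Lambda_1$ by $\log\Lambda_1=1+2C_0/\mu^2$. Then $|p|<\mu/2$ on a subset of $\{r+s\leq\Lambda_1r\}$ whose weight in $M_+$ is at least $\frac12\Lambda_1^{-1/2}$. Also $M_+\varpi\leq1+2C_*/(r-1)$. Using \eqref{eq:tail} for large $s$, we obtain
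\[
M_+|p|\leq\mu\Big(1+\frac{2C_*}{r-1}\Big)-c+o(1),\qquad c=\tfrac14\mu\Lambda_1^{-1/2},
\]
as $t\to\infty$, uniformly for bounded $r$. We insert this in \eqref{eq:q}, and the result in \eqref{eq:p}. By \eqref{eq:norad} and \eqref{eq:tail},
\[
|p|\leq\Big(1+\frac{C_*}{r-1}\Big)^2\Big[\mu\Big(1+\frac{2C_*}{r-2}\Big)-c\Big]+o(1)\leq\mu\varpi-c+o(1).
\]
Since $c$ does not depend on $r$, this contradicts the definition of $\mu$.

Thus $p\to0$ uniformly for bounded $r$, and by \eqref{eq:q} we have $q\to0$ in $L^2$ on the segments above, if their length is bounded. On $\{\rho\geq\rho_1\}$, \eqref{eq:p} also gives $|p|\lesssim r^{1/2}$. By continuity from $\sigma=+\infty$, and since $0<\chi<\pi$, on this set we have
\begin{equation}\label{eq:branch}
|\alpha-\vartheta|\lesssim|p|/r\lesssim r^{-1/2},\qquad|\beta+\pi-\vartheta|\lesssim|q|/r .
\end{equation}

\textbf{Passage through the collar.} Let $t_j\to\infty$, and let $\sigma_j$ be the last point with $r(t_j,\sigma_j)=\rho_1+3$. As long as $|r-\rho_1-3|\leq1$ on the line $\sigma=\sigma_j$, this line stays in $\{\rho\geq\rho_1\}$, because $\rho\geq r-1$ there. By \eqref{eq:branch}, $X_t\to0$ in $L^2_{loc}$ on this part of the line. So, by continuity, $r\to\rho_1+3$ locally uniformly in $t-t_j$.

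Translate in $t,\sigma,z$, and relabel the rays so that $u=v=t$ on the line. Then $A=B=\frac12$ there. The values of $(t,\sigma,X,\alpha)$ on $u=v$ converge locally uniformly to those of the static catenoid at radius $\rho_1+3$, and those of $\beta$ converge in $L^1_{loc}$.

On a fixed square $|u|,|v|\leq S$ we now read \eqref{eq:null} as an evolution in $|v-u|$. Suppose that $(t,\sigma,X)$ is within $\frac12$ of its value for the catenoid up to some value of $|v-u|$. Then $r\geq\frac12$. Hence $A$ and $B$ are bounded, and the right sides of \eqref{eq:null} are bounded and Lipschitz in the unknowns. By Gr\"onwall's inequality all unknowns converge in $L^1$ on the segments $v-u=$ const, uniformly in the constant. The functions $t,\sigma,X$ are uniformly Lipschitz, so they converge uniformly. This improves the assumption. For large $j$ the whole square therefore belongs to the solution, as in Lemma \ref{lem:cauchy}(a). Finally $\alpha$ converges uniformly too, since it solves $d\alpha=(\sin\alpha\,dt-dz)/(2r)$ along left-moving rays.

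So the translates converge locally to the entire catenoid. By \eqref{eq:hump}, for each $\lambda$ the set $\{r\leq\lambda\}$ stays at a bounded distance from $\sigma_j$. Hence the same argument, started from the left end, finds the same collar, and it gives uniform convergence of $e^{i\beta}$. The sequence $t_j$ was arbitrary. It follows that $\sup_{|s|\leq1}|\sigma_0(t+s)-\sigma_0(t)|\to0$, and we obtain $\sigma_c$ by interpolating $\sigma_0$ smoothly between the integers. All the assertions of the proposition now hold on $\{r\leq\lambda\}$.

\textbf{Uniformity in $\JJ_T$.} By \eqref{eq:hump} and reflection, it remains to consider points of $\JJ_T$ with $\rho\geq\lambda$, where $\lambda$ is large. At these points $y\geq\lambda-2$ and $|\alpha|\lesssim\lambda^{-1/2}$. The right-moving ray through such a point last crossed $\rho=\lambda$ after time $T$. At that crossing $|\beta+\pi|\lesssim\lambda^{-1}$, if $T$ is large. The equation
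\begin{equation}\label{eq:betahat}
D_+(\beta+\pi)=-\frac{\sin(\beta+\pi)+\sin\alpha}{2r}
\end{equation}
then keeps $|\beta+\pi|\lesssim\lambda^{-1/2}$. Hence $\limsup\Theta(T)\lesssim\lambda^{-1/2}$ for every large $\lambda$.
\end{proof}

\subsection{The unstable mode}
\begin{proof}[Proof of Proposition \ref{prop:leave}]
All constants in this proof are absolute. We shall choose a large $C_2$, and then $\eta\leq C_2^{-2}$ small. Take $T>n$ so that $\Theta(T)\leq\eta^2$, and $|\sigma_c'|\leq\eta$ for $t\geq T$. Fix a nonzero $f\geq0$ in $C_0^\infty(-1,1)$. At time $T$ replace $\chi$ by $\chi-\eps f(y)$, as in Lemma \ref{lem:cauchy}(b), and give equal labels to rays that meet at time $T$. The difference $\Xi=(a,b,\hat a,\hat b,\xi)$ is supported in $\JJ_T$ for $t\geq T$. At $t=T$,
\[
-a=b=\eps f,\qquad e^{\hat a}=e^{\hat b}=\sin\chi/\sin\tilde\chi,\qquad\xi=0 .
\]
Let $Z(t)$ be the norm of $\jy^{1/2}\Xi$ in $L^2\cap L^\infty(dy)$. The perturbed solution of \eqref{eq:null} exists as long as $Z\leq\eta$, and we work on this time interval.

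\textbf{The linearized system.} In the coordinates $(t,y)$ we have $D_\pm=D\pm\partial_y$, where $D=\partial_t+h\partial_y$, $h(t,0)=-\sigma_c'/r$ and $h_y=-K$. So $|h_y|\lesssim\eta$ and $|h|\lesssim\eta\jy$ in $\JJ_T$. Write $\xi=(\zeta-iw)e^{i\theta}$, and let $\simeq$ denote equality up to $O(\eta|\Xi|)$. With
\[
F_1=\frac{y(a+b)}{2\jy^2}-\frac{y\zeta+w}{\jy^4},\qquad w_+=-a-\frac\zeta{\jy^2},\qquad w_-=b+\frac\zeta{\jy^2},
\]
the system \eqref{eq:diff} reads
\begin{equation}\label{eq:lin}
\begin{gathered}
D_-a\simeq F_1+\frac{\hat b}{\jy^2},\qquad D_+b\simeq-F_1-\frac{\hat a}{\jy^2},\qquad D_-\hat a\simeq D_+\hat b\simeq-\frac{w_++w_-}{2\jy^2},\\
D_\pm w\simeq w_\pm,\qquad D_+\zeta\simeq\hat a+\frac w{\jy^2},\qquad D_-\zeta\simeq-\hat b-\frac w{\jy^2}.
\end{gathered}
\end{equation}
It follows that $D_\mp w_\pm\simeq\frac y{2\jy^2}(w_+-w_-)+\frac2{\jy^4}w$. Put
\[
\phi=\jy^{1/2}w,\qquad\phi_\pm=\jy^{1/2}\Big(w_\pm\pm\frac{yw}{2\jy^2}\Big),\qquad V=\frac{6+y^2}{4\jy^4},
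\]
and write $\phi_\pm=\phi_0\pm\phi_1$. Up to errors $O(\eta\jy^{1/2}|\Xi|)$,
\begin{equation}\label{eq:wave}
D\phi=\phi_0,\qquad\partial_y\phi=\phi_1,\qquad D_\mp\phi_\pm=V\phi .
\end{equation}
The operator $\mathcal L=-\partial_y^2-V$ has essential spectrum $[0,\infty)$ and exactly one negative eigenvalue $-k^2$. This is because $V>0$ and the zero energy solution $y\jy^{-1/2}$ has a single zero; see also \cite[Section 2.2]{DKSW}. Let $g>0$ be the normalized eigenfunction, which decays exponentially. Define
\[
\ell_\pm=\int(\phi_0\pm k\phi)\,g\,dy,\qquad\mathcal Q=\int(\phi_0^2+\phi_1^2-V\phi^2)\,dy .
\]
Then \eqref{eq:wave} gives $\ell_\pm'=\pm k\ell_\pm+O(\eta Z)$ and $\mathcal Q'=O(\eta Z^2)$. At $t=T$ we have $\ell_+=\ell_-\sim Z\sim\eps$.

\textbf{The bootstrap.} Assume that $Z\leq C_2\ell_+$ on an interval starting at $T$. Then $\ell_+'\geq\frac k2\ell_+$. Consequently $-\frac12\ell_+\leq\ell_-\leq2\ell_+$ and $\mathcal Q\lesssim\ell_+^2$. Here and below the implicit constants do not depend on $C_2$. Since $\mathcal L\geq0$ on $g^\perp$,
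\[
\|\phi_0\|_{L^2}^2\leq\mathcal Q+\tfrac14(\ell_+-\ell_-)^2+C\eta Z^2\lesssim\ell_+^2 .
\]
Transport along $D$ or $D_\pm$ for time $s$ multiplies the $L^2$ and $L^\infty$ norms, with or without the weight $\jy^{1/2}$, by at most $C\langle s\rangle^{1/2}e^{C\eta s}\lesssim e^{ks/4}$. So a source of size $O(\ell_+)$ produces a solution of size $O(\ell_+)$.

The first equation in \eqref{eq:wave} now bounds $\phi$ in $L^2$. Then $\mathcal Q$ bounds $\phi_1$ in $L^2$, and the second equation bounds $\phi$ in $L^\infty$. The third equation bounds $\phi_\pm$ in $L^\infty$. Finally \eqref{eq:lin} bounds $\hat a$ and $\hat b$, then $\zeta$, and hence $a$ and $b$. We obtain $Z\leq C\ell_+$, and the choice $C_2=2C$ closes the argument.

\textbf{Conclusion.} Since $\ell_+\lesssim Z$ and $\ell_+$ grows exponentially, $Z$ reaches $\eta$ at a finite time. At this time
\[
\int\phi_0\,g\,dy\geq\frac{\ell_+}4\geq\frac\eta{4C_2},\qquad\|\phi_0\|_{L^2}\lesssim\eta,\qquad\phi_0=\jy^{1/2}(\chi-\tilde\chi).
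\]
So $|\tilde\chi-\chi|\geq c\eta$ at a point with $|y|\leq Y_0$, where $c$ and $Y_0$ depend only on $C_2$. As $|\cos\chi|\leq\eta^2$, at this point we have $|\cos\tilde\chi|>c\eta/4=:\eta_0$, as well as $\tilde r<Y_0+3=:R_1$ and $\tilde t>n$. By Lemma \ref{lem:cauchy}(a), these strict inequalities hold at some point of every global solution with datum near $d_\eps$. Since $d_\eps\to d$, the proof is complete.
\end{proof}

\section{Global existence under faster decay}

We now show that the restriction on $\delta$ in Theorem \ref{thm:main} is necessary.

\begin{theorem}\label{thm:sharp}
There is a smooth embedded datum $d_*$, at rest and equal to the catenoid outside a compact set, with the following property. For $N\geq3$ and $\delta\geq\frac12$, all data in a neighbourhood of $d_*$ in $\XX^{N,\delta}$ are global.
\end{theorem}

\begin{proof}
Fix $\eps_0$ small, then $R$ large, and then $\eps_1\ll\eps_0/R$. Replace the part $r\leq R$ of the curve \eqref{eq:cat} by a vertical segment. Round off the two corners convexly, along arcs of length at most $\eps_1$. Let $d_*$ be this curve at rest, and let $I$ be its vertical part. Here $\alpha\in(0,\pi)$ is the angle of the tangent and $\beta=\alpha-\pi$. To the right of $I$ we have $E\lesssim R\eps_1$, and beyond the corner $p=0$.

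Let $d$ be close to $d_*$. Then initially $E\leq\eps_0$ to the right of $I$. Because $\delta\geq\frac12$, we also have $|p|\leq\eps_0$ beyond the corner. Let $\JJ$ be the causal future of $I$, and put $\tau=t+R$. Implicit constants below do not depend on $R$.

\textbf{The exterior.} Lemma \ref{lem:end} applies on and to the right of the right boundary of $\JJ$. Consider a point there whose left-moving ray has its foot beyond the corner. By \eqref{eq:p} and \eqref{eq:tail} we have $|p|\lesssim\sqrt{\eps_0}$, and so
\begin{equation}\label{eq:slope}
\frac1{2r}<\alpha<\frac2r .
\end{equation}
The other points lie in the domain of determinacy of the corner. There $t\lesssim\eps_1$ and the angles change by $O(\eps_1/R)$ along rays, so $1/(4R)<\alpha<2$ and $-\pi<\beta<-1$. In particular $\sin\alpha>0$ everywhere in the exterior. Now \eqref{eq:angles} preserves the initial bounds $-\frac54\pi<\beta<-1$. So $r$ and $\sin\chi$ are bounded away from zero to the right of $\JJ$, and by reflection also to the left. On the boundary of $\JJ$ we have $|r-\tau|\leq2$ and $|z|\lesssim\log\tau$.

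\textbf{The interior.} We make the bootstrap assumption that up to some time
\begin{equation}\label{eq:boot}
0<\alpha<\pi,\qquad-\pi<\beta<0,\qquad r>\tau/2\qquad\text{in }\JJ .
\end{equation}
Then $F=z_\sigma>0$, so $|z|\lesssim\log\tau$ in $\JJ$. Along left-moving rays $\alpha$ increases and $z$ decreases. Along right-moving rays $\beta$ decreases.

For a point of $\JJ$, let $\tau_+$ and $\tau_-$ be the values of $\tau$ at which its left-moving and right-moving rays entered $\JJ$. They equal $R$ for rays that start in $I$. Along the left-moving ray we have $d(\alpha/\tau)\leq\tau^{-2}|dz|$. If its foot is beyond the corner, then \eqref{eq:slope} gives
\begin{equation}\label{eq:alpha}
\alpha\lesssim\tau_+^{-2}\,\tau\log\tau .
\end{equation}
We compute the $\sigma$-distance between the two entry points along the two rays, and also along the boundary of $\JJ$. This gives
\[
\tfrac14\sum_\pm(\tau^2-\tau_\pm^2)\leq CR\log R+\sum_\pm(\tau_\pm^2-R^2).
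\]
Let $t_0$ be a large multiple of $\log R$. For $t\geq t_0$ it follows that $\tau_\pm^2-R^2\geq\frac1{10}(\tau^2-R^2)$ for one of the two signs. The corresponding ray entered after time $t/10$. So its foot is beyond the corner, and $\tau_\pm\gtrsim\tau$. By \eqref{eq:alpha} or its reflection,
\begin{equation}\label{eq:min}
\min(\alpha,|\beta|)\lesssim\tau^{-1}\log\tau\qquad\text{in }\JJ\cap\{t\geq t_0\}.
\end{equation}
We can now improve \eqref{eq:boot}.

\emph{(i) The radius.} We have $r>\frac23\tau$ for $t\leq t_0$ and on the boundary of $\JJ$. At an interior minimum of $r(t,\cdot)$ we have $\cos\alpha=\cos\beta=r_t$. For $t\geq t_0$ this exceeds $\frac34$, by \eqref{eq:min}. Hence $r>\frac23\tau$ persists.

\emph{(ii) The angles.} By monotonicity and the bounds at entry, $\alpha\gtrsim1/\tau$ and $-\beta\gtrsim1/\tau$. A right-moving ray enters $\JJ$ with $\beta>-2$, and $\beta$ changes by $O(t_0/R)$ before time $t_0$. So $\beta+\pi$ can reach the value $1$ only after $t_0$. From then on, \eqref{eq:min} gives $\alpha\lesssim\tau^{-1}\log\tau$ on the ray, and \eqref{eq:betahat} gives
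\[
D_+\big(\sqrt r\,(\beta+\pi)\big)=\frac{(\beta+\pi)\cos\alpha-\sin(\beta+\pi)-\sin\alpha}{2\sqrt r}\geq-\frac\alpha{\sqrt r}.
\]
The integral of the right side is $O(R^{-1/2}\log R)$, so $\sqrt r\,(\beta+\pi)\geq1$. By reflection, $\sqrt r\,(\pi-\alpha)\geq1$.

Thus \eqref{eq:boot} holds on $[0,T(d))$, and $r$ and $\sin\chi$ are bounded away from zero on bounded time intervals. By Proposition \ref{prop:local}, $T(d)=\infty$.
\end{proof}

\end{document}
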